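\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\def\Zd{\mathbb{Z}^d}
\def\Rd{\mathbb{R}^d}
\def\P{\mathbf{P}}
\def\E{\mathbf{E}}
\def\cn{\leftrightarrow}
\def\off{\text{ off }}
\def\cH{\mathcal H}
\def\cR{\mathcal R}
\def\cT{\mathcal T}
\def\cW{\mathcal W}
\def\cL{\mathcal L}
\newcommand{\br}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Critical window with free boundary conditions]{The critical window of high-dimensional percolation with free boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study high-dimensional bond percolation inside a box, or any Lipschitz domain, dilated by a factor $N$. We prove that the phase transition takes place at a point $p_N$ with $p_N-p_c\sim c\lambda_1N^{-2}$, where $\lambda_1$ is the lowest Dirichlet eigenvalue of the domain. In a window of width $N^{-d/3}$ around $p_N$ the largest clusters have size of order $N^{2d/3}$, and their rescaled sizes converge to Aldous' limit for the critical Erd\H{o}s--R\'enyi graph. Each of them fills the domain according to the Dirichlet ground state. The shift and the rate at which clusters merge are both governed by a two-arm amplitude of the kind that underlies the bi-infinite incipient cluster.
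\end{abstract}

\maketitle

\section{Introduction}

\paragraph{\bf Percolation.}
Join two sites of $\Zd$ by a bond if they are nearest neighbours or, in the spread-out model, if their $\ell^\infty$-distance is at most $L$. We write $x\sim y$ in either case, and set $L=1$ in the first. Under $\P_p$ the bonds are open independently with probability $p$, and we realise these measures as one increasing family $(\omega_p)$. Let $\tau_p(x)=\P_p(0\cn x)$, let $p_c$ be the critical value, and put $\tau=\tau_{p_c}$. The event $\{x\cn Y\off Z\}$ requires an open path from $x$ to $Y$ that uses no site of $Z$. We write $\br x=\max(|x|,1)$, $Q_n(x)=x+[-n,n]^d$ and $Q_n=Q_n(0)$.

\medskip
\paragraph{\bf Free boundary conditions.}
Let $D\subset\Rd$ be a bounded connected open set with Lipschitz boundary, for instance a cube. Put
\[
\Lambda=ND\cap\Zd,\qquad V=N^d,
\]
and keep only the bonds with both endpoints in $\Lambda$. We denote the cluster of $x$ by $C(x)$, and list all clusters in decreasing order of size as $C_1,C_2,\dots$. The question is at which $p$, and in what manner, large clusters emerge in this finite graph.

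\subsection{Assumptions}
We treat the nearest-neighbour model with $d\ge11$, and the spread-out model with $d>6$ and $L$ large. Apart from $d>6$, only the following three facts about these models are used.

First, by \cite{FH,Hara,HHS} there is $A_d\in(0,\infty)$ with
\begin{equation}\label{A1}
\tau(x)=A_d|x|^{2-d}(1+o(1))\qquad\text{as }|x|\to\infty.
\end{equation}
Second, by \cite[Theorems 1.1 and 1.2]{HMS}, for $0\le\varepsilon\le p_c/2$ and $r\ge1$,
\begin{equation}\label{A2}
\tau_{p_c-\varepsilon}(x)\le C\br x^{2-d}e^{-c\sqrt\varepsilon|x|},\qquad
\P_{p_c-\varepsilon}(0\cn Q_r^c)\le Cr^{-2}e^{-c\sqrt\varepsilon r}.
\end{equation}
In particular $\sum_x\tau_{p_c-\varepsilon}(x)\le C/\varepsilon$, and critical clusters are finite.

Third, by \cite[Theorem 1.1]{CCHS1} there is a probability measure $\nu$, the incipient infinite cluster, such that for every cylinder event $\mathcal E$,
\begin{equation}\label{A3}
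\P_{p_c}(\mathcal E\mid 0\cn Y\off Z)\longrightarrow\nu(\mathcal E)\qquad\text{as }n\to\infty,
\end{equation}
uniformly over all $Y,Z\subset\Zd\setminus Q_n$ for which the conditioning has positive probability.

We also use the BK inequality, Russo's formula, the tree-graph inequalities \cite{AN} and the usual convolution estimates for power laws \cite[Proposition 1.7]{HHS}.

\subsection{Finite-size scaling}
With periodic boundary conditions the picture is well understood. The torus has a window of width $V^{-1/3}$ around $p_c$ in which the largest clusters have size of order $V^{2/3}$, as in the Erd\H{o}s--R\'enyi graph \cite{BCHSS,HH,HMS}. Blanc-Renaudie and Nachmias \cite{BN} proved that the rescaled sizes converge to the limit found by Aldous \cite{Aldous}, following the corresponding result for the hypercube \cite{BBN}.

With free boundary conditions there is no trace of this behaviour at $p_c$. The susceptibility is of order $N^2$, and the largest cluster has about $N^4$ sites \cite{Aizenman,CH}. Whether the random graph exponents reappear at a shifted value of $p$ belongs to a long debate in the physics literature; see \cite{BKW,KB}. Michta, Park and Slade \cite{MPS} proved a statement of this kind for the hierarchical $|\varphi|^4$ model, and Liu, Park and Slade \cite{LPS} conjecture it for short-range models, including percolation. The closest rigorous result for percolation that we know is due to Gu, Hutchcroft and Li \cite{GHL}. For $d\ge9$ and under \eqref{A1}, they show that the threshold of an infinite slab of width $N$ exceeds $p_c$ by an amount of order $N^{-2}$.

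\subsection{Main result}
We first define the constant that fixes the shift. For finite $S\subset\Zd$ let
\[
a(S)=\lim_{|y|\to\infty}\P_{p_c}(0\cn y\off S)/\tau(y).
\]
The limit exists by \eqref{A3}, see Lemma~\ref{lem:mix}. It lies in $[0,1]$ and decreases in $S$. Let $C_R(u)$ be the set of sites joined to $u$ by an open path of length at most $R$, and put
\begin{equation}\label{eq:kappa}
F(u)=\sum_{v\sim u}a(C_R(u)-v),\qquad \kappa_R=\frac{\nu[F(0)]}{1-p_c},\qquad \kappa=\lim_{R\to\infty}\kappa_R .
\end{equation}
The last limit is decreasing. Informally, $\kappa$ measures the chance that an infinite arm from a neighbour of the origin avoids an independent incipient infinite cluster at the origin.

Let $\Omega_d$ be the area of the unit sphere, and let
\[
\cH=-\frac{\Delta}{(d-2)\Omega_dA_d},
\]
so that $\cH^{-1}$ has kernel $A_d|x-y|^{2-d}$ on $\Rd$. Let $\lambda_1$ be the lowest Dirichlet eigenvalue of $-\Delta$ in $D$. Let $\phi>0$ be its eigenfunction, with $\int\phi^2=1$; extended by zero, it is continuous on $\Rd$. Then $\cH\phi=\mu\phi$ in $D$, where $\mu=\lambda_1/((d-2)\Omega_dA_d)$.

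Finally, let $\zeta(t)=(\zeta_1(t),\zeta_2(t),\dots)$ be the ranked lengths of the excursions of $s\mapsto W_s+ts-s^2/2$ above its running minimum, where $W$ is a standard Brownian motion.

\begin{theorem}\label{thm:main}
We have $\kappa\in(0,\infty)$. There are a sequence $p_N$, and sequences $a_N,b_N$ bounded away from $0$ and $\infty$, such that
\begin{equation}\label{eq:shift}
p_N=p_c+\Big(\frac{\lambda_1}{(d-2)\Omega_dA_d\,\kappa}+o(1)\Big)N^{-2},
\end{equation}
and such that the following holds for every $t\in\mathbb R$ at $p=p_N+a_NtN^{-d/3}$.
\begin{enumerate}
\item[(i)] The sequence $b_NN^{-2d/3}(|C_1|,|C_2|,\dots)$ converges in distribution to $\zeta(t)$ in $\ell^2$.
\item[(ii)] For each $i$, the uniform measure on $C_i/N$ converges weakly, in probability, to $\phi(x)\,dx/\int\phi$.
\end{enumerate}
\end{theorem}

For the unit cube, $\lambda_1=d\pi^2$ and $\phi$ is a product of sines. The second result describes the range between $p_c$ and $p_N$, where the susceptibility stays of order $N^2$.

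\begin{theorem}\label{thm:below}
Fix $0\le\lambda<\mu$ and let $p=p_c+\lambda/(\kappa N^2)$. Then $x\mapsto N^{-2}\E_p|C(\lfloor Nx\rfloor)|$ converges in $L^1(D)$ to the solution $u\in H^1_0(D)$ of $(\cH-\lambda)u=1$.
\end{theorem}

\subsection{Motivation for this work}
Cabezas, Fribergh, Heydenreich and J\'arai \cite{CFHJ} showed that the probability of disjoint arms from the origin to $x$ and $x'$ is asymptotic to a constant times $\tau(x)\tau(x')$. They called the limiting conditional law the bi-infinite incipient cluster, and proposed it as a tool for the geometry of large critical clusters. On $\Zd$ that programme has since advanced a long way. It now covers the chemical distance and the resistance \cite{CCHS2}, the $k$-point functions and the super-Brownian limit \cite{BH,CCHS3}, and the random walk \cite{RW}.

Two arms are also what a pivotal bond sees, so their amplitude dictates how the model responds to a change in $p$. We use this in a finite domain, where the arms become far longer than $N^2$ and cross the domain many times.

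\subsection{Contribution and strategy of proof}
The graph $\Lambda$ is not transitive, and $p_N-p_c$ is far larger than the width of the window. Thus neither symmetry nor a comparison with $p_c$ gives access to the window.

Our main tool is an approximate resolvent identity for the two-point function (Proposition~\ref{prop:res}). It remains valid inside the window, and after the removal of an arbitrary set of $O(V^{2/3})$ sites. It forces the two-point function to converge to a solution of a Dirichlet problem. This locates $p_N$, and it shows that in the window the two-point function has rank one to leading order.

Taking one large cluster as the removed set, we deduce that the number of bonds between two large clusters is asymptotically a product of their weights (Proposition~\ref{prop:rate}). Sprinkling then yields a multiplicative coalescent.

The last step follows the plan of \cite{BBN,BN}, including the use of a second moment for the number of bonds between clusters. The use of \eqref{A3} to factorise arms and to obtain laws of large numbers comes from \cite{CCHS2,CCHS3}. The bound in Lemma~\ref{lem:plateau} is a free-boundary counterpart of the torus plateau of \cite{HMS}.

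\subsection{Open problems}
We do not prove that $b_N$ converges. The proof gives $a_N=(b_N\int\phi)^2/\kappa$, and identifying the limit would require a three-arm version of Lemma~\ref{lem:twoarm}. Also, the error in \eqref{eq:shift} is not shown to be smaller than the width of the window, so the centring $p_N$ is defined implicitly. It would be interesting to find the next terms, and to prove convergence of the clusters as metric spaces.

\subsection{Organisation}
Section~\ref{sec:exp} contains the expansion, and Section~\ref{sec:two} passes to the limit in it. Theorem~\ref{thm:main} is proved in Section~\ref{sec:sizes}. The diagrams are estimated in Section~\ref{sec:diag}, and two auxiliary bounds are in the appendix.

We write $\lesssim$ for an inequality up to a constant. Constants may depend on the model, on $D$ and on parameters that have been fixed, but never on $N$ or $R$. The symbol $o(1)$ refers to $N\to\infty$, followed by $R\to\infty$ where $R$ is present and not declared fixed. We put $n=\lceil\log N\rceil$. The assumption $d>6$ often enters as $N^2=o(V^{1/3})$.

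\section{Expansion of the two-point function}\label{sec:exp}

For $B\subset\Lambda$ let
\[
T^B_p(x,y)=\P_p(x\cn y\off B\cup\Lambda^c),\qquad T_p=T_p^\varnothing,\qquad
\chi(p)=\frac1{|\Lambda|}\sum_{x,y}T_p(x,y).
\]
Kernels on $\Lambda$ are multiplied as matrices and compared entrywise. Put
\[
g(x,y)=\br{x-y}^{2-d},\qquad J=g+\chi(p)/V .
\]
We work in one of two settings, with $K$ and $M$ fixed.
\begin{enumerate}
\item[(I)] $\Lambda=ND\cap\Zd$, \ $p_c\le p\le p_c+KN^{-2}$, \ $\chi(p)\le MV^{1/3}$ and $|B|\le MV^{2/3}$.
\item[(II)] $\Lambda=\Zd$, \ $p=p_c$ and $B=\varnothing$. Here $\chi(p)$ is replaced by $0$ in all bounds, so $J=g$.
\end{enumerate}
In both settings $q=p_c-m'N^{-2}$ for a fixed $m'>0$. By \eqref{A2} there is $c=c(m')>0$ with
\[
T_q\lesssim g_*,\qquad g_*(x,y):=g(x,y)e^{-c|x-y|/N}.
\]

\begin{proposition}\label{prop:res}
The constant $\kappa$ is positive, and uniformly in either setting,
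\begin{equation}\label{eq:res}
T^B_p=T^B_q+\kappa(p-q)\,T^B_qT^B_p+o(J).
\end{equation}
\end{proposition}

\subsection{Expanding along a sprinkled bond}
Let $C^B(x)$ be the cluster of $x$ in $\Lambda\setminus B$. For $r\le p$ define
\[
\Phi^B_{r,p}(x,y)=\sum_{u\sim v}\E_r\Big[\mathbf 1\{u\in C^B(x)\}\,T_p^{B\cup C^B(x)}(v,y)\Big],
\]
where the sum runs over ordered pairs of neighbours in $\Lambda$.

Suppose $r<p$, and condition on the cluster $\mathcal C=C^B(x)$ in $\omega_r$. The bonds leaving $\mathcal C$ are open in $\omega_p$ independently, with probability $s=(p-r)/(1-r)$. The bonds not touching $\mathcal C$ are unaffected by the conditioning. Let $\mathcal N$ count the pairs $u\sim v$ such that $u\in\mathcal C$, the bond $uv$ is open in $\omega_p$, and $v\cn y$ off $B\cup\mathcal C$ in $\omega_p$. By considering the last exit of a path from $\mathcal C$, we get
\begin{equation}\label{eq:step}
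T^B_p(x,y)-T^B_r(x,y)=\P(\mathcal N\ge1),\qquad \E\,\mathcal N=s\,\Phi^B_{r,p}(x,y).
\end{equation}

\begin{lemma}\label{lem:plateau}
Let $\Lambda=ND\cap\Zd$ and $p_c\le p\le p_c+KN^{-2}$. Then $T_p\lesssim J$, and hence $\sum_yT_p(x,y)\lesssim N^2+\chi(p)$. The constants depend only on $K$.
\end{lemma}

\begin{proof}
Let $G=N^{-2}g$. Taking $r=p_c$ in \eqref{eq:step} gives $T_p\lesssim g+GT_p$. On $\Lambda$ we have $Gg\lesssim g$. Also $G^k\lesssim1/V$ for some $k=k(d)$, by Young's inequality and the local $L^a$-integrability of $|x|^{2-d}$ for some $a>1$. Iteration gives $T_p\lesssim g+G^kT_p$, and transposition gives $T_p\lesssim g+T_pG^k$. Inserting the second bound in the first,
\[
T_p\lesssim g+G^kT_pG^k\lesssim g+V^{-2}\sum_{x,y}T_p(x,y).\qedhere
\]
\end{proof}

\subsection{Separating the two arms}
We need two cases: $r=q$ with $\Gamma=g_*$, and, in setting (I), $r=p$ with $\Gamma=J$. In both, $T_r\lesssim\Gamma$.

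Let $\pi$ be the $\P_p$-probability that the cluster of the origin in $\Zd$ has more than $R/2$ sites. This event is local and critical clusters are finite, so $\pi=o(1)$. Define
\begin{align*}
\Theta(u,w,z)&=(\Gamma(u,w)\wedge\pi)\,\Gamma(w,z)+\Gamma(u,w)\,(\Gamma(w,z)\wedge\pi),\\
\Psi(w,z)&=\sum_u\Theta(u,w,z)J(u,z).
\end{align*}

Suppose $x$ and $z$ lie in the cluster of $u$, but $z\notin C_R(u)$. Take a shortest open path from $u$ to $z$, and an open path from $x$ stopped at its first site $w$ on that path. This gives three disjoint connections, and one of the two pieces of the first path is longer than $R/2$. By the BK inequality,
\begin{equation}\label{eq:tree}
\P_r\big(x\in C^B(u),\ z\in C^B(u)\setminus C_R(u)\big)\lesssim\sum_w\Gamma(x,w)\Theta(u,w,z).
\end{equation}
Here $C_R(u)$ is taken in $\Lambda\setminus B$.

\begin{lemma}\label{lem:twoarm}
Let $E=E(x,y)$ be the set of $u\in\Lambda$ for which $Q_n(u)$ meets $B\cup\{x,y\}\cup\Lambda^c$. Then, at the entry $(x,y)$,
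\[
\big|\Phi^B_{r,p}-(1-p_c)\kappa\,T^B_rT^B_p\big|\lesssim o(1)\,\Gamma J+\Gamma\mathbf 1_EJ+\Gamma\Psi J.
\]
\end{lemma}

\begin{proof}
A site $u\in E$ contributes at most a constant times $\Gamma(x,u)J(u,y)$ to each term on the left. So let $u\notin E$ and $v\sim u$, and write $\mathcal C=C^B(u)$.

A path from $v$ to $y$ that avoids $C_R(u)$ but not $\mathcal C$ visits some $z\in\mathcal C\setminus C_R(u)$. Hence, by BK,
\[
0\le T_p^{B\cup C_R(u)}(v,y)-T_p^{B\cup\mathcal C}(v,y)\lesssim\sum_{z\in\mathcal C\setminus C_R(u)}J(u,z)J(z,y).
\]
By \eqref{eq:tree}, replacing $\mathcal C$ by $C_R(u)$ in $\Phi^B_{r,p}$ costs at most a constant times $\Gamma\Psi J$.

For fixed $R$ the set $C_R(u)-u$ has finitely many possible values, and $Q_n(u)$ contains neither obstacles nor targets. Lemma~\ref{lem:mix} therefore gives
\begin{align*}
\sum_{v\sim u}T_p^{B\cup C_R(u)}(v,y)&=(F(u)+o(1))\,T^B_p(u,y),\\
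\E_r[F(u);\,x\in\mathcal C]&=((1-p_c)\kappa_R+o(1))\,T^B_r(x,u).
\end{align*}
Sum over $u\notin E$ and use $\kappa_R\to\kappa$.
\end{proof}

The following estimates are proved in Section~\ref{sec:diag}.

\begin{proposition}\label{prop:diag}
In settings \textup{(I)} and \textup{(II)} the following hold.
\begin{enumerate}
\item[(a)] For every $E\subset\Lambda$ we have $g_*\mathbf 1_EJ\lesssim(|E|^{2/d}\wedge N^2)\,J$.
\item[(b)] If $\Gamma=g_*$, then $\Psi J=o(J)$. Also $\Psi'J=o(J)$, where $\Psi'(w,z)=N^{-2}\big((g_*J)(w,z)\big)^2$.
\item[(c)] If $\Gamma=J$ and $\chi(p)\ge N^2$, then uniformly in $w$ and $u$ respectively,
\[
\sum_z\Psi(w,z)\le o(1)+C\chi(p)^3/V,\qquad\sum_{w,z}\Theta(u,w,z)g(z,u)=o(1),
\]
where $C$ does not depend on $M$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:res}]
Use \eqref{eq:step} with $r=q$, so that $s\lesssim N^{-2}$. We have $0\le\E\mathcal N-\P(\mathcal N\ge1)\le\E[\mathcal N(\mathcal N-1)]$. Applying the tree-graph inequality to both three-point functions,
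\[
\E[\mathcal N(\mathcal N-1)]\le s^2\sum_{u\sim v}\sum_{u'\sim v'}\P_q(u,u'\in C(x))\,\P_p(v,v'\in C(y))\lesssim N^{-2}(g_*\Psi'J)(x,y).
\]
This is $o(J)$ by Proposition~\ref{prop:diag}(a),(b).

In Lemma~\ref{lem:twoarm} we have $|E|\lesssim(|B|+2)n^d+nN^{d-1}=o(V)$. So all three errors there are $o(N^2J)$, again by (a) and (b). Since $s(1-p_c)=(1+o(1))(p-q)$, this proves \eqref{eq:res}.

If $\kappa$ were zero, setting (II) would give $\tau_q(x)\sim\tau(x)$ for $x=Ne_1$ and every $m'$. This contradicts \eqref{A1} and \eqref{A2} when $m'$ is large.
\end{proof}

\section{Convergence of the two-point function}\label{sec:two}

We identify a function $u$ on $\Zd$ with the step function $u(\lfloor Nx\rfloor)$ on $\Rd$, and extend functions on $\Lambda$ by zero. The norm $\|\cdot\|_1$ and the inner product $(\cdot,\cdot)$ refer to Lebesgue measure. At a lattice site, $\phi(x)$ stands for $\phi(x/N)$. For $m\ge1$ put
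\[
q_m=p_c-\frac m{\kappa N^2},\qquad\cT^B_m=N^{-2}T^B_{q_m},\qquad \cT_m=\cT_m^\varnothing,\qquad\cR_m=(\cH+m)^{-1}\text{ on }\Rd.
\]
Let $D_\delta$ be the set of points of $D$ at distance more than $\delta$ from $\partial D$.

\subsection{The limiting equation}

\begin{lemma}\label{lem:massive}
Fix $m\ge1$ and $\delta>0$. Uniformly over $u\colon\Lambda\to[0,1]$ and $|B|\le MV^{2/3}$,
\begin{align}
\cT^B_mu&\le\cR_mu+o(1)&&\text{everywhere},\label{eq:up}\\
\cT_mu&\ge\cR_mu-C\delta^{-1}e^{-c\delta\sqrt m}-o(1)&&\text{on }D_\delta,\label{eq:low}\\
\|\cT_mu-\cT^B_mu\|_1&=o(1),\label{eq:obst}
\end{align}
where $C$ and $c$ do not depend on $m$ or $\delta$.
\end{lemma}

\begin{proof}
By \eqref{A2}, the step functions $k_N=N^{d-2}\tau_{q_m}$ are dominated by the integrable function $C|x|^{2-d}e^{-c|x|}$. Let $k$ be a weak subsequential limit in $L^1(\Rd)$, and let $k_0(x)=A_d|x|^{2-d}$.

Apply \eqref{eq:res} in setting (II) and use \eqref{A1}. For $x\ne0$ the convolution term converges to $m(k*k_0)(x)$, because domination controls the singularity of $k_0$. So $k_N\to k_0-m\,k*k_0$ pointwise, and hence in $L^1$. Thus $k+m\,k*k_0=k_0$. Applying $\cH$ shows that $k$ is the kernel of $\cR_m$. Since $T^B_{q_m}(x,z)\le\tau_{q_m}(z-x)$, this gives \eqref{eq:up}.

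Next let $x/N\in D_\delta$, and let $\mathcal C$ be the cluster of $x$ in $\Zd$ at $q_m$. The tree-graph inequality gives $\E|\mathcal C|^2\lesssim(N^2/m)^3$. By Cauchy--Schwarz and \eqref{A2},
\[
\sum_z\big(\tau_{q_m}(z-x)-T_{q_m}(x,z)\big)\le\E\big[|\mathcal C|;\,\mathcal C\not\subset\Lambda\big]\lesssim N^2\delta^{-1}e^{-c\delta\sqrt m},
\]
which gives \eqref{eq:low}.

Finally, $T_{q_m}(x,z)-T^B_{q_m}(x,z)\le\sum_{b\in B}\tau_{q_m}(b-x)\tau_{q_m}(z-b)$ by BK. So the norm in \eqref{eq:obst} is $O(|B|N^2/V)=o(1)$.
\end{proof}

\begin{lemma}\label{lem:pde}
Let $\theta,\lambda\ge0$ and $|B_N|\le MV^{2/3}$. Suppose that $u_N\colon\Lambda\to[0,C]$ satisfies, for each $m\ge1$,
\[
\big\|u_N-\cT^{B_N}_m\big(\theta+(\lambda+m)u_N\big)\big\|_1\to0.
\]
Then every subsequence has a further subsequence that converges in $L^1$ to some $u\in H^1_0(D)$ with $\cH u=\lambda u+\theta$ in $D$.
\end{lemma}

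\begin{proof}
Pass to a weak-$*$ limit $u\ge0$ in $L^\infty$; it vanishes outside $D$. Put $f_m=\theta\mathbf 1_D+(\lambda+m)u$. Since $\cR_mu_N\to\cR_mu$ pointwise and boundedly, Lemma~\ref{lem:massive} gives
\begin{equation}\label{eq:pde1}
u\le\cR_mf_m\ \text{ a.e.},\qquad\limsup_N\|u_N-\cR_mf_m\|_{L^1(D_\delta)}\le C_\delta\,m\,e^{-c\delta\sqrt m}.
\end{equation}
The second bound also holds with $u$ in place of $u_N$. Letting $m\to\infty$ and then $\delta\to0$ shows that $u_N\to u$ in $L^1$.

For $\psi\in C_c^\infty(D)$, that bound gives
\[
m\,(\psi-m\cR_m\psi,\,u)=(m\cR_m\psi,\ \theta\mathbf 1_D+\lambda u)+O(m^2e^{-c\sqrt m}),
\]
where $c$ depends on $\psi$. As $m\to\infty$ this becomes $(\cH\psi,u)=(\psi,\theta+\lambda u)$.

The first inequality in \eqref{eq:pde1} gives
\[
m\,(u,\,u-m\cR_mu)\le\big(u,\ m\cR_m(\theta\mathbf 1_D+\lambda u)\big),
\]
and the right side is bounded in $m$. On the Fourier side, the left side increases to a positive multiple of $\int|\xi|^2|\hat u(\xi)|^2d\xi$. Hence $u\in H^1(\Rd)$. As $u$ vanishes outside the Lipschitz domain $D$, it lies in $H^1_0(D)$.
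\end{proof}

\subsection{Locating the window}
From now on $K=2\mu/\kappa$. Define
\[
\cW_M=\{p:\ M^{-1}V^{1/3}\le\chi(p)\le MV^{1/3}\}.
\]

\begin{proposition}\label{prop:loc}
For each $M$ we have $\kappa N^2(p-p_c)\to\mu$ uniformly over $p\in\cW_M$. In particular, $\cW_M$ is covered by setting \textup{(I)} for large $N$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:loc} and Theorem~\ref{thm:below}]
Take any sequence of values $p$ in setting (I). Along a subsequence,
\[
\kappa N^2(p-p_c)\to\lambda,\qquad N^2/(N^2+\chi(p))\to\theta.
\]
The functions $u_N=T_p1/(N^2+\chi(p))$ are bounded by Lemma~\ref{lem:plateau}. Summing \eqref{eq:res} over $y$, with $q=q_m$, verifies the hypothesis of Lemma~\ref{lem:pde}. A limit $u\ge0$ satisfies $\int u=(1-\theta)|D|$. Testing its equation against $\phi$ gives
\[
(\mu-\lambda)(u,\phi)=\theta\int\phi .
\]
If $\theta>0$, then $\lambda<\mu$. If $\theta=0$, then $u\ne0$ and so $\lambda=\mu$.

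In particular $\lambda=2\mu$ is impossible. Hence $\chi(p_c+KN^{-2})>MV^{1/3}$ for large $N$. Also $\chi(p_c)\lesssim N^2$. As $\chi$ is increasing, $\cW_M$ lies in setting (I). There $\theta=0$, which proves the proposition.

If $\lambda<\mu$ is fixed, then $p$ lies below $\cW_M$, so it is in setting (I), and $\theta>0$. Thus $N^{-2}T_p1\to u/\theta$ along the subsequence. This is the unique solution of the equation in Theorem~\ref{thm:below}.
\end{proof}

\subsection{The two-point function in the window}
For $p\in\cW_M$ we have $J\lesssim g+V^{-2/3}$. Define
\[
\alpha_B(y)=\frac1V\sum_z\phi(z)T^B_p(z,y),\qquad\text{so that }\alpha_B(y)\lesssim V^{-2/3}.
\]

\begin{proposition}\label{prop:rank}
Uniformly over $p\in\cW_M$, $|B|\le MV^{2/3}$ and $y\in\Lambda$, the following hold.
\begin{enumerate}
\item[(a)] $\|T^B_p(\cdot,y)-\alpha_B(y)\phi\|_1=o(V^{-2/3})$.
\item[(b)] Fix $R$. For all $v\in\Lambda$ and $B_0\subset B\cap Q_{(R+1)L}(v)$,
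\[
\big|T^B_p(v,y)-a(B_0-v)\phi(v)\alpha_B(y)\big|\lesssim g(v,y)+V^{-2/3}\Big(o(1)+\sum_{b\in B\setminus B_0}g(v,b)\Big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Consider any sequence of triples $(p,B,y)$. Let $u_N=(V^{2/3}T^B_p(\cdot,y))\wedge C$, with $C$ so large that the part removed is $O(V^{2/3}g(\cdot,y))$. That part has $L^1$-norm $O(N^2V^{-1/3})=o(1)$, and so does $V^{2/3}T^B_{q_m}(\cdot,y)$. The operators $\cT^B_m$ are bounded on $L^1$.

By \eqref{eq:res} and Proposition~\ref{prop:loc}, Lemma~\ref{lem:pde} therefore applies with $\theta=0$ and $\lambda=\mu$. The lowest eigenvalue is simple, so every limit $u$ equals $(u,\phi)\phi$. Since $(u_N,\phi)=V^{2/3}\alpha_B(y)+o(1)$, the claim follows.

(b) Fix $m\ge1$. By \eqref{eq:res},
\[
T^B_p(v,y)=(\mu+m)\sum_z\cT^B_m(v,z)T^B_p(z,y)+O(g(v,y))+o(J(v,y)).
\]
The difference $T^B_p(z,y)-\alpha_B(y)\phi(z)$ is $O(J(z,y))$ for every $z$. By (a), it is $o(V^{-2/3})$ outside a set of $o(V)$ sites. Proposition~\ref{prop:diag}(a) then gives
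\[
T^B_p(v,y)=\alpha_B(y)\,(\mu+m)\cT^B_m\phi(v)+O(g(v,y))+o(J(v,y)).
\]
By BK, replacing $B$ by $B_0$ changes $(\mu+m)\cT^B_m\phi(v)$ by at most
\[
C(\mu+m)N^{-2}\sum_{b\in B\setminus B_0}g(v,b)\sum_z\tau_{q_m}(z-b)\lesssim\sum_{b\in B\setminus B_0}g(v,b),
\]
with a constant independent of $m$.

It remains to show that $(\mu+m)\cT^{B_0}_m\phi(v)-a(B_0-v)\phi(v)$ tends to zero uniformly, as $N\to\infty$ and then $m\to\infty$. Note that $(\mu+m)\cR_m\phi\to\phi$ uniformly as $m\to\infty$, since $\phi$ is continuous with compact support.

If $v/N\notin D_\delta$, then by \eqref{eq:up} both terms are in the limit at most $\sup_{D\setminus D_\delta}\phi$, which is small for small $\delta$. If $v/N\in D_\delta$, then Lemma~\ref{lem:mix} gives
\[
\cT^{B_0}_m(v,z)=(a(B_0-v)+o(1))\cT_m(v,z)\qquad\text{for }z\notin Q_n(v).
\]
The sites $z\in Q_n(v)$ contribute $O(n^2N^{-2})$. Now \eqref{eq:up} and \eqref{eq:low} finish the proof.
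\end{proof}

\section{Convergence of the cluster sizes}\label{sec:sizes}

Define the weight of a cluster $A$ by $w(A)=\sum_{x\in A}\phi(x)$. Sums over $A$ run over all clusters of $\Lambda$. For $\eta>0$ and large $N$, let $p(\eta)$ be the solution of $\chi(p)=\eta V^{1/3}$.

\subsection{Bounds on large and small clusters}

\begin{lemma}\label{lem:apriori}
There are $\eta_0,C_0>0$ such that the following hold for fixed $\eta\le\eta_0$ and $\delta,t>0$, once $N$ is large.
\begin{enumerate}
\item[(a)] With $k=\delta V^{2/3}$, we have $\sup_x\E_{p(\eta)}[|C(x)|\wedge k]\le C_0\sqrt k$.
\item[(b)] There is $M=M(\eta,t)$ such that $[p(\eta),p(\eta)+tV^{-1/3}]\subset\cW_M$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first derive an inequality of Aizenman--Newman type \cite{AN}. Let $p\in\cW_M$ and $\chi=\chi(p)$. Russo's formula says that $(1-p)\,\partial_pT_p=\Phi^\varnothing_{p,p}$. Sum Lemma~\ref{lem:twoarm}, with $r=p$, over $x$ and $y$.

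By Cauchy--Schwarz, $\sum_{x,y}(T_pT_p)(x,y)\ge|\Lambda|\chi^2$. The sites of $E(x,y)$ contribute $o(V)\chi^2+O(Vn^2\chi)$. By Proposition~\ref{prop:diag}(c), the remaining errors are at most $V\chi^2(o(1)+C\chi^3/V)$, with $C$ independent of $M$. So there is $\eta_0>0$ such that, for every $M$ and large $N$,
\begin{equation}\label{eq:AN}
\chi'(p)\ge\tfrac12\kappa\,\chi(p)^2\qquad\text{whenever }M^{-1}V^{1/3}\le\chi(p)\le\eta_0V^{1/3}.
\end{equation}

(a) Let $p'=p(\eta)-k^{-1/2}$. We claim that $\chi(p')\le2\sqrt k/\kappa$. Otherwise \eqref{eq:AN} holds on $[p',p(\eta)]$ for a suitable $M$, and integration gives a contradiction. By Proposition~\ref{prop:loc} we have $p'\ge p_c$, so $\E_{p'}|C(x)|\lesssim\sqrt k$ by Lemma~\ref{lem:plateau}. Now sum the bound of Lemma~\ref{lem:entropy} over $j\le\lceil k\rceil$.

(b) Let $p=p(\eta)+tV^{-1/3}$ and $k=\lceil V^{2/3}\rceil$. Lemma~\ref{lem:entropy}, with $p'=p(\eta)$, gives
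\[
\P_p(|C(x)|\ge k)\lesssim V^{-1/3},\qquad\E_p[|C(x)|\wedge k]\lesssim V^{1/3}.
\]
Let $\mathcal Z$ be the number of sites in clusters of size at least $k$. Then $\E\mathcal Z\lesssim V^{2/3}$ and $|C_1|\le k+\mathcal Z$.

We use the universal tightness theorem \cite[Theorem 2.2]{Hut}: on any finite graph, $\P(|C_1|\ge\ell)\le1/e$ implies $\P(|C_1|\ge\alpha\ell)\le e^{-\alpha/9}$ for all $\alpha\ge1$. Together with Markov's inequality, it yields $\E|C_1|^2\lesssim V^{4/3}$.

Put $X=\E\sum_{A:|A|\ge k}|A|^2$. The BK inequality gives $\E\mathcal Z^2\le X+(\E\mathcal Z)^2$. Therefore
\[
X\le\E[\mathcal Z|C_1|]\lesssim V^{2/3}(X+V^{4/3})^{1/2},
\]
so $X\lesssim V^{4/3}$. The smaller clusters contribute $O(V^{4/3})$ to $\E\sum_A|A|^2=|\Lambda|\chi(p)$ as well. Hence $\chi(p)\lesssim V^{1/3}$.
\end{proof}

\subsection{Laws of large numbers}

\begin{lemma}\label{lem:lln}
Uniformly over $p\in\cW_M$ and $\psi\colon\Lambda\to[-1,1]$, and for fixed $R$,
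\begin{align}
\E_p\sum_A\Big(\sum_{x\in A}\psi(x)-(\psi,\phi)\,w(A)\Big)^2&=o(V^{4/3}),\label{eq:lln1}\\
\E_p\sum_A\Big(\sum_{x\in A}\phi(x)F(x)-(1-p_c)\kappa_R\,w(A)\Big)^2&=o(V^{4/3}).\label{eq:lln2}
\end{align}
Here $F$ is defined by \eqref{eq:kappa}, with $C_R(x)$ taken in $\Lambda$.
\end{lemma}

\begin{proof}
Let $f=\psi-(\psi,\phi)\phi$, so that $(f,\phi)=o(1)$. The left side of \eqref{eq:lln1} is $\sum_{x,y}f(x)T_p(x,y)f(y)$. By Proposition~\ref{prop:rank}(a), the sum over $x$ is $o(V^{1/3})$, uniformly in $y$.

Let $\bar F=F-(1-p_c)\kappa_R$. The left side of \eqref{eq:lln2} is
\[
\sum_{x,y}\phi(x)\phi(y)\,\E_p[\bar F(x)\bar F(y);\,x\cn y].
\]
The pairs with $y\in Q_{2n}(x)$ or $Q_n(x)\not\subset\Lambda$ contribute $o(V^{4/3})$, by Lemma~\ref{lem:plateau}.

For any other pair, reveal the bonds touching $C_{R-1}(y)$. This determines $F(y)$. It also turns $\{x\cn y\}$ into a connection from $x$ to $C_R(y)\setminus C_{R-1}(y)$ off $C_{R-1}(y)\cup\Lambda^c$. By Lemma~\ref{lem:mix}, the conditional mean of $\bar F(x)$ given this connection is $o(1)$. So the summand is $o(T_p(x,y))$.
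\end{proof}

\subsection{The rate at which clusters merge}
Let $e(A,B)$ be the number of bonds between $A$ and $B$. Let $\cL_\delta$ be the set of clusters with at least $\delta V^{2/3}$ sites. For $p\in\cW_M$ we have $\E_p\sum_A|A|^2\lesssim V^{4/3}$. Hence $\E_p|\cL_\delta|$ is bounded, and $V^{-2/3}|C_1|$ is tight.

\begin{proposition}\label{prop:rate}
Fix $\eta\le\eta_0$ and $\delta>0$. At $p=p(\eta)$,
\[
V^{-1/3}\max_{A\ne B\in\cL_\delta}\Big|e(A,B)-(1-p_c)\kappa\,\frac{w(A)w(B)}V\Big|\longrightarrow0\quad\text{in probability.}
\]
\end{proposition}

\begin{proof}
By tightness it suffices to consider clusters $B$ with $\delta V^{2/3}\le|B|\le MV^{2/3}$, for a fixed $M$. Write $\sum'_B$ for the sum over these. Put $\beta=(1-p_c)\kappa\,w(B)/V$, so that $\beta\lesssim V^{-1/3}$. For $\delta'\le\delta$ define
\[
\mathcal S(B)=\sum_{A\in\cL_{\delta'},\,A\ne B}\big(e(A,B)-\beta w(A)\big)^2 .
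\]
We show that
\begin{equation}\label{eq:goal}
\limsup_NV^{-2/3}\,\E\sum\nolimits'_B\mathcal S(B)\lesssim\sqrt{\delta'},
\end{equation}
with a constant independent of $\delta'$. Since $\cL_\delta\subset\cL_{\delta'}$, letting $\delta'\to0$ then proves the claim.

\smallskip\noindent\emph{Step 1: reduction to the two-point function.}
Condition on $B$ being a cluster, and write $\E^B$ for the conditional expectation. The rest of the configuration is percolation on $\Lambda\setminus B$. Let $f(v)$ be the number of neighbours of $v$ in $B$, so that $e(A,B)=\sum_{v\in A}f(v)$.

Call a pair $v,y$ \emph{near} if $y\in Q_{(R+2)L}(v)$, and \emph{far} otherwise. Split $e(A,B)^2=\sum_{v,y\in A}f(v)f(y)$ accordingly into $e_{\rm near}(A)+e_{\rm far}(A)$. Then
\begin{multline*}
\mathcal S(B)\le\sum_{A\ne B}\big(e_{\rm far}(A)-2\beta e(A,B)w(A)+\beta^2w(A)^2\big)\\
+\sum_{A\in\cL_{\delta'},A\ne B}e_{\rm near}(A)+2\beta\sum_{A\notin\cL_{\delta'}}e(A,B)w(A).
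\end{multline*}
By Markov's inequality, the $\E^B$-expectation of the second sum is $O(R^d|B|V^{-1/3}/\delta')=o(V^{2/3})$. By Lemma~\ref{lem:apriori}(a) and monotonicity in the graph, that of the third is
\[
O(\beta|B|\sqrt{\delta'}V^{1/3})=O(\sqrt{\delta'}V^{2/3}).
\]

For the first sum, define
\[
\mathrm{Err}(y)=\sum_{v\text{ far from }y}f(v)T^B_p(v,y)-\beta V\alpha_B(y).
\]
Expanding shows that the $\E^B$-expectation of the first sum equals
\[
\sum_y\big(f(y)-\beta\phi(y)\big)\mathrm{Err}(y)-\beta\sum_{v,y\text{ near}}f(v)\phi(y)T^B_p(v,y).
\]
It is therefore at most $\sum_y(f(y)+\beta\phi(y))|\mathrm{Err}(y)|$.

\smallskip\noindent\emph{Step 2: the error term.}
Put
\[
W(B)=\sum_{u\in B}\phi(u)F(u),\qquad U(B)=\sum_{u\in B}\ \sum_{z\in B\setminus C_R(u)}g(u,z).
\]
Apply Proposition~\ref{prop:rank}(b) to each pair $u\in B$, $v\sim u$, with $B_0=C_R(u)$. By the uniform continuity of $\phi$, the main terms add up to $\alpha_B(y)(W(B)+o(V^{2/3}))$. Omitting the sites $v$ near $y$ changes this by $O(R^dV^{-2/3})$. Hence
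\[
|\mathrm{Err}(y)|\lesssim V^{-2/3}\big(|W(B)-\beta V|+U(B)\big)+o(1)+\sum_{v\text{ far from }y}f(v)g(v,y).
\]

We sum this against $f+\beta\phi$, whose total mass is $O(V^{2/3})$. If $v,y$ are far and $u\sim v$, $z\sim y$, then $z\notin C_R(u)$. So the last term contributes $O(U(B)+\beta|B|N^2)$, and $\beta|B|N^2=o(V^{2/3})$. Thus
\[
\sum_y(f(y)+\beta\phi(y))|\mathrm{Err}(y)|\lesssim|W(B)-\beta V|+U(B)+o(V^{2/3}).
\]

\smallskip\noindent\emph{Step 3: averaging over $B$.}
By \eqref{eq:lln2}, Cauchy--Schwarz and $\kappa_R\to\kappa$, we have $\E\sum'_B|W(B)-\beta V|=o(V^{2/3})$. Since $|B|\ge\delta V^{2/3}$, the bound \eqref{eq:tree} and Proposition~\ref{prop:diag}(c) give
\begin{align*}
\E\sum\nolimits'_BU(B)&\lesssim V^{-2/3}\sum_{u,x,z}g(u,z)\,\P_p\big(x\in C(u),\,z\in C(u)\setminus C_R(u)\big)\\
&\lesssim V^{-2/3}\chi(p)\sum_{u,w,z}\Theta(u,w,z)g(z,u)=o(V^{2/3}).
\end{align*}
As $\E|\cL_\delta|$ is bounded, this proves \eqref{eq:goal}.
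\end{proof}

\subsection{Proof of the main theorem}
For a finite positive vector $\mathbf x=(x_i)$ and $h>0$, let $\mathcal G(\mathbf x,h)$ be the random graph in which $i$ and $j$ are joined independently with probability $1-e^{-hx_ix_j}$. The mass of a component is the sum of its $x_i$. Put $S_k=\sum_ix_i^k$. We use two results of Aldous.

By \cite[Proposition 4]{Aldous}, the ranked component masses of $\mathcal G(\mathbf x,h)$ converge in distribution to $\zeta(t)$ in $\ell^2$ along any sequence for which
\begin{equation}\label{eq:aldous}
S_3/S_2^3\to1,\qquad h-1/S_2\to t,\qquad\max_ix_i/S_2\to0.
\end{equation}
By \cite[Lemma 17]{Aldous}, if a weighted graph with ranked component masses $\mathbf y$ is enlarged, by adding edges or increasing weights, to one with masses $\mathbf y'$, then
\begin{equation}\label{eq:l2}
\|\mathbf y'-\mathbf y\|_2^2\le\|\mathbf y'\|_2^2-\|\mathbf y\|_2^2.
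\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $\kappa>0$ by Proposition~\ref{prop:res}, and $\kappa<\infty$ because $F$ is bounded. In Steps 1--3 we fix a small $\eta\le\eta_0$ and take $N$ large. Write $p_*=p(\eta)$ and $\chi=\chi(p_*)=\eta V^{1/3}$.

\smallskip\noindent\emph{Step 1: the initial weights.}
All constants in this step are independent of $\eta$. Let $\sigma_k=\sum_Aw(A)^k$ in $\omega_{p_*}$. Lemma~\ref{lem:plateau} and the tree-graph inequalities give
\[
\E\sigma_k\lesssim V\chi^{2k-3}\qquad(2\le k\le6).
\]
Conditioning on one cluster can only make the others smaller, so $\operatorname{Var}\sigma_k\le\E\sigma_{2k}$.

For $k=2,3$ there are matching lower bounds. We have $\sum_{x,y}T_{p_*}(x,y)=|\Lambda|\chi$, and every row sum is $O(\chi)$. So the pairs with a point in a sufficiently thin macroscopic boundary layer carry at most half of this sum. Outside that layer $\phi$ is bounded below. Hence $\E\sigma_2\gtrsim V\chi$.

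Next take $\ell=c\chi^2$. Since $w(A)\lesssim|A|$, Lemma~\ref{lem:apriori}(a) gives $\E\sigma_2\le CV\sqrt\ell+\E\sigma_3/\ell$. For small $c$ this yields $\E\sigma_3\gtrsim V\chi^3$.

Define
\[
\gamma=\frac{(\E\sigma_3)^{1/3}}{\E\sigma_2}\asymp V^{-2/3},\qquad x_A=\gamma w(A),\qquad S_k=\gamma^k\sigma_k.
\]
Then $\E S_2\asymp\eta$ and $\E S_3=(\E S_2)^3$. Moreover $\operatorname{Var}S_k\lesssim\eta^3(\E S_k)^2$ for $k=2,3$, and $\E S_4\lesssim\eta^5$. By the inequalities of Chebyshev and Markov, the three quantities
\begin{equation}\label{eq:three}
\eta^{-3/2}\Big(\frac{S_3}{S_2^3}-1\Big),\qquad\eta^{-1/2}\Big(\frac1{S_2}-\frac1{\E S_2}\Big),\qquad\eta^{-1/4}\,\frac{\max_Ax_A}{S_2}
\end{equation}
are bounded in probability as $N\to\infty$ and then $\eta\to0$.

For $|t|\le\eta^{-1/2}$ put $h=1/\E S_2+t$, which is positive for small $\eta$. Put also
\[
p=p_*+\frac{V\gamma^2h}\kappa=p_N+a_NtV^{-1/3},\qquad p_N=p_*+\frac{V\gamma^2}{\kappa\,\E S_2},\qquad a_N=\frac{V^{4/3}\gamma^2}\kappa,
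\]
and $b_N=V^{2/3}\gamma/\int\phi$. Then $a_N\asymp b_N\asymp1$ and $p-p_*\lesssim V^{-1/3}/\eta$.

\smallskip\noindent\emph{Step 2: sprinkling between large clusters.}
By Lemma~\ref{lem:apriori}(b), $p\in\cW_M$ for some $M=M(\eta)$. Given $\omega_{p_*}$, each closed bond is open in $\omega_p$ independently with probability $s=(p-p_*)/(1-p_*)$. So distinct $p_*$-clusters $A$ and $B$ are joined by a bond of $\omega_p$ independently, with probability $1-(1-s)^{e(A,B)}$.

Fix $\delta>0$, and let $\cL_\delta$ refer to $\omega_{p_*}$. Proposition~\ref{prop:rate} gives
\[
\max_{A\ne B\in\cL_\delta}\big|-e(A,B)\log(1-s)-h\,x_Ax_B\big|\to0\quad\text{in probability},
\]
uniformly in $t$. As $|\cL_\delta|$ is tight, the resulting graph on $\cL_\delta$ can be coupled to agree with $\mathcal G((x_A)_{A\in\cL_\delta},h)$ with probability tending to one. Let $\mathbf y$ be its ranked component masses.

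\smallskip\noindent\emph{Step 3: the small clusters.}
Let $\mathbf y'$ be the ranked values of $\gamma w$ over the clusters of $\omega_p$. Then $\|\mathbf y'\|_2^2-\|\mathbf y\|_2^2$ is a sum of terms $\gamma^2\phi(x)\phi(y)$. It runs over the pairs that are connected in $\omega_p$, but not through members of $\cL_\delta$ alone.

For such a pair, there is a self-avoiding chain of $p_*$-clusters from $x$ to $y$, linked by bonds of $\omega_p$, which contains some $A\notin\cL_\delta$. Condition on $A$. Either $x\in A$, or $x$ is connected off $A$ to the outer endpoint of an open bond leaving $A$. The same holds for $y$, and the two connections are disjoint. Summing over $x$ and $y$ with BK, Lemma~\ref{lem:plateau} and Lemma~\ref{lem:apriori}(a), we obtain from \eqref{eq:l2}
\[
\E\|\mathbf y'-\mathbf y\|_2^2\lesssim\gamma^2\,(1+s\chi(p))^2\,\E\sum_{A\notin\cL_\delta}|A|^2\le C(\eta)\sqrt\delta.
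\]
Lemma~\ref{lem:apriori}(a) also shows that restricting to $\cL_\delta$ changes $S_2$ and $S_3$ by $O(\sqrt\delta)$ in expectation.

\smallskip\noindent\emph{Step 4: choice of the parameters.}
For each large integer $j$ let $\eta=1/j$. Choose $\delta_j$ small, and then an increasing sequence $N_j$, so that the following hold for $N\ge N_j$ and $|t|\le\sqrt j$.
\begin{itemize}
\item The bounds of Step 1 are valid, and $|\kappa N^2(p_N-p_c)-\mu|\le1/j$. This is possible by Proposition~\ref{prop:loc}.
\item With probability at least $1-1/j$, the coupling of Step 2 succeeds, $\|\mathbf y'-\mathbf y\|_2\le1/j$, and the restriction to $\cL_{\delta_j}$ changes $S_2$ and $S_3$ by at most $\eta^5$.
\item The left side of \eqref{eq:lln1} at $p$ is at most $V^{4/3}/j$.
\end{itemize}
For $N_j\le N<N_{j+1}$, define $p_N$, $a_N$ and $b_N$ using $\eta=1/j$. Then \eqref{eq:shift} holds.

Fix $t$. By \eqref{eq:three}, the vector $(x_A)_{A\in\cL_{\delta_j}}$ satisfies \eqref{eq:aldous} in probability. So $\mathbf y$, and hence $\mathbf y'$, converges in distribution to $\zeta(t)$.

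By \eqref{eq:lln1} with $\psi=1$, the vectors $(\gamma w(A))_A$ and $(b_NV^{-2/3}|A|)_A$, indexed by the clusters of $\omega_p$, are at $\ell^2$-distance tending to zero in probability. Ranking does not increase this distance, which proves (i). Since $\zeta_i(t)>0$ almost surely, (ii) follows from \eqref{eq:lln1} applied to continuous functions $\psi$.
\end{proof}

\section{Bounding the diagrams}\label{sec:diag}

\begin{proof}[Proof of Proposition~\ref{prop:diag}]
Write $\chi=\chi(p)$.

(a) One of $|x-u|$ and $|u-y|$ is at least $|x-y|/2$. Hence
\[
g(x,u)g(u,y)\lesssim g(x,y)\big(g(x,u)+g(u,y)\big).
\]
This is also the inequality behind the H-reduction of \cite{CFHJ}. It remains to note that, for every $z$,
\[
\sum_{u\in E}g(z,u)e^{-c|x-u|/N}\lesssim|E|^{2/d}\wedge N^2 .
\]

(b) Three kinds of kernel act boundedly on $J$:
\begin{equation}\label{eq:bounded}
\sum_z\br{w-z}^{-d-1/2}J(z,y)\lesssim J(w,y),\qquad g_*J\lesssim N^2J,\qquad\frac1V\sum_{z}J(z,y)\lesssim J(w,y).
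\end{equation}
The first is a convolution estimate, and the second is (a). The third is needed only in setting (I), where $J\gtrsim(N^2+\chi)/V$.

With $\epsilon=1/(4(d-2))$ we have $g(x,y)\wedge\pi\le\pi^\epsilon\br{x-y}^{1/4}g(x,y)$. Write $\Theta_g$ for $\Theta$ with $\Gamma=g$. The convolution estimate and $d\ge7$ give
\begin{equation}\label{eq:allg}
\sum_u\Theta_g(u,w,z)g(u,z)\lesssim\pi^\epsilon\br{w-z}^{25/4-2d}\le\pi^\epsilon\br{w-z}^{-d-1/2}.
\end{equation}
For $\Gamma=g_*$ it follows that
\[
\Psi(w,z)\lesssim\pi^\epsilon\br{w-z}^{-d-1/2}+\frac{N^2\chi}V\,g_*(w,z).
\]
Since $\pi=o(1)$ and $N^4\chi/V=o(1)$, the bounds \eqref{eq:bounded} give $\Psi J=o(J)$.

Next,
\[
(g_*g)(w,z)\lesssim\br{w-z}^{4-d}\wedge N^2\br{w-z}^{2-d}\le N^{3/4}\br{w-z}^{13/4-d}.
\]
Using $d\ge7$ again,
\[
\Psi'(w,z)\lesssim N^{-1/2}\br{w-z}^{-d-1/2}+\frac{N^2\chi^2}{V^2}.
\]
Since $N^2\chi^2/V=o(1)$, the bounds \eqref{eq:bounded} give $\Psi'J=o(J)$.

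(c) Each sum is a triangle with one vertex fixed. Expand $J=g+\chi/V$, and use $J\wedge\pi\le g\wedge\pi+\chi/V$. The term in which no line is replaced by $\chi/V$ is $o(1)$, by \eqref{eq:allg} and translation invariance.

In every other term one line is the constant $\chi/V$, and the other two can be summed freely. A line $J$ sums to $O(\chi)$, and a line $g$ to $O(N^2)$. So these terms contribute $O(\chi^3/V)$ to the first sum, and $O(N^2\chi^2/V)=o(1)$ to the second.
\end{proof}

\appendix
\section{Auxiliary bounds}

We need \eqref{A3} at parameters that tend to $p_c$. For completeness we deduce this from the critical case.

\begin{lemma}\label{lem:mix}
Fix a cylinder event $\mathcal E$, a finite set $S$ and $v\sim0$. As $n\to\infty$ and $p\to p_c$, uniformly over $Y,Z\subset\Zd\setminus Q_n$,
\begin{align*}
\P_p(\mathcal E,\ 0\cn Y\off Z)&=(\nu(\mathcal E)+o(1))\,\P_p(0\cn Y\off Z),\\
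\P_p(0\cn Y\off Z\cup S)&=(a(S)+o(1))\,\P_p(0\cn Y\off Z),\\
\P_p(v\cn Y\off Z)&=(1+o(1))\,\P_p(0\cn Y\off Z).
\end{align*}
\end{lemma}

\begin{proof}
Given $\varepsilon>0$, choose $\ell$ so that $\mathcal E$ depends only on bonds in $Q_{\ell-L}$, and so that \eqref{A3} holds with error $\varepsilon$ for sets outside $Q_{\ell-L}$. Let $n\ge\ell$.

Reveal the set $\mathcal K$ of sites connected to $Y$ off $Z\cup Q_\ell$, together with the bonds touching $\mathcal K$. Let $Y'$ be the set of sites of $Q_\ell$ joined to $\mathcal K$ by an open bond. The conditioning event becomes $\{0\cn Y'\off Z\cup\mathcal K\}$, and the sets $Y'$, $Z$ and $\mathcal K$ lie outside $Q_{\ell-L}$.

If $Y'\ne\varnothing$, this event has probability at least some $c(\ell)>0$. Adding $Q_{\ell'}^c$ to the obstacles changes it by probability at most $\P_p(0\cn Q_{\ell'}^c)$. This is less than $\varepsilon c(\ell)$ if $\ell'$ is large and $p$ is close to $p_c$. We are left with finitely many cylinder events, whose probabilities are continuous in $p$. Averaging over $(\mathcal K,Y')$ proves the first statement.

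For the second, the case $0\in S$ is trivial. Otherwise take $\mathcal E$ to be the event that all bonds touching $S$ are closed. Then
\[
\P_p(0\cn Y\off Z\cup S)=\P_p(\mathcal E,\ 0\cn Y\off Z)/\P_p(\mathcal E).
\]
This also shows that $a(S)=\nu(\mathcal E)/\P_{p_c}(\mathcal E)$ exists.

For the third, the connections from $0$ and from $v$ coincide when the bond $0v$ is open. Apply the first statement to this event, once centred at $0$ and once at $v$. The two $\nu$-probabilities that arise are equal, since the uniqueness in \eqref{A3} makes $\nu$ symmetric. They are at least $p_c$ by the Harris inequality.
\end{proof}

The next bound is a case of the relative entropy method of Dewan and Muirhead \cite{DM}; see also \cite{Hut2}.

\begin{lemma}\label{lem:entropy}
For $p'<p$ in a fixed compact subset of $(0,1)$, and all $j\ge1$,
\[
\P_p(|C(x)|\ge j)\le\Big(\frac2j+C(p-p')^2\Big)\,\E_{p'}|C(x)|.
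\]
Moreover, the term $(2/j)\E_{p'}|C(x)|$ may be replaced by $2\P_{p'}(|C(x)|\ge j)$.
\end{lemma}

\begin{proof}
Explore $C(x)$ one bond at a time. At most $C|C(x)|$ bonds are revealed. By the chain rule, the relative entropy of the law of the exploration at $p'$ with respect to its law at $p$ is at most $C(p-p')^2\E_{p'}|C(x)|$. Relative entropy bounds the squared Hellinger distance. So for the event $\mathcal E=\{|C(x)|\ge j\}$,
\[
\Big(\sqrt{\P_p(\mathcal E)}-\sqrt{\P_{p'}(\mathcal E)}\Big)^2\le C(p-p')^2\,\E_{p'}|C(x)|.
\]
This gives the second form of the bound, and Markov's inequality gives the first. When we sum over $j$ in Lemma~\ref{lem:apriori}, it is the second form that we use.
\end{proof}

\end{document}
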